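\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\R}{\mathbb{R}}\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\bL}{\mathbf{L}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Obs}{Obs}\DeclareMathOperator{\ev}{ev}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{Optimal control of waves in periodic media on large time intervals by the Bloch wave method}
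\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article studies the control of waves in a medium with a small period $\eps>0$ on time intervals that grow as $\eps\to0$. We admit all frequencies up to an arbitrary multiple of $1/\eps$, including band edges and band crossings, and determine when and how fast they can be controlled uniformly in $\eps$. In the whole space, this is possible in polynomial time from every periodic open set if and only if no Fermi surface contains a line. In a bounded domain, it is possible from every neighbourhood of the boundary if and only if the periodic operator has no eigenvalue. In both cases the admissible times $\eps^{1-s}$, $s\ge2$, are characterized by the flatness of the Bloch bands. The conditions hold at all frequencies for smooth planar and for smooth isotropic media. At low frequencies they hold, with $s=2$, for all bounded measurable media. As an application, we approximate a linear-quadratic optimal control problem with localized control and horizon $T$ by a dispersive problem with constant coefficients. The error is $O(\eps^{2M}T)$ for any prescribed $M\in\N$.
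\end{abstract}

\noindent{\bf Keywords:} Optimal control, uniform controllability, periodic homogenization, Bloch analysis

\smallskip\noindent{\bf MSC: 35B27, 35L05, 49J20, 93B07}

\section{Introduction}

Waves in composite materials are commonly modelled by equations whose coefficients have a small period $\eps>0$. On bounded time intervals, long waves are described by the homogenized wave equation. On intervals of length $\eps^{-2}$ and beyond, dispersion appears and effective equations of higher order are needed \cite{SS,DLS,BG}. In addition, data that are not adapted to the microstructure typically put a fixed part of their energy into waves whose length is comparable to the period \cite{BFM}. The homogenized equation does not see this part.

In optimal control, Lamacz-Keymling and Yousept \cite{LY} constructed effective problems of arbitrary order for an elliptic state equation. They proposed to do the same for waves on large time intervals. If the control acts only in a part of the medium, this leads to a question that goes back to Lions \cite{Li}: which waves can be controlled at a cost that is uniform in $\eps$, from where, and how fast?

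This paper answers the question for large times in two geometries, and then constructs the effective problems. Let $A\in L^\infty(\R^n;\R^{n\times n})$ be symmetric, uniformly elliptic and $\Z^n$-periodic, and set $A^\eps(x):=A(x/\eps)$. Let $G$ be $\R^n$ or a bounded open set, and let $L_\eps:=-\nabla\cdot A^\eps\nabla$ be the self-adjoint operator with form domain $H^1_0(G)$. For an open control region $\omega\subset G$ we consider
\begin{equation}\label{wave}
\partial_t^2y+L_\eps y+y=1_\omega u\qquad\text{in }(0,T)\times G .
\end{equation}
The zero-order term is that of \cite{LY}. All functions are complex-valued. The energy of a state $\mathbf y=(y,\partial_ty)$ is
\[
\cE^\eps(\mathbf y):=\int_G|\partial_ty|^2+\nabla\bar y\cdot A^\eps\nabla y+|y|^2\,dx .
\]

For fixed $T$, uniform controllability fails already in one dimension \cite{ABR}. One therefore controls only the projection of the state onto a range of eigenvalues of $L_\eps$. In one dimension, Castro and Zuazua \cite{Ca,CZ} reached eigenvalues up to $c\eps^{-2}$ with small $c$. Lebeau \cite{Le} used Bloch waves to obtain a low-frequency result in higher dimensions under a geometric control condition. For boundary controls and oscillating $A$, Lin and Shen \cite{LS} reached the range $\eps^{-2/3}$. This was recently extended to $\eps^{-1}$ in \cite{GWW} and to $\eps^{-4/3}$ in \cite{HZ}.

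These results stay near the bottom of the first Bloch band, and they require that all rays meet the control region. We work with interior controls and large times, and we need neither restriction. In particular, we treat the band edges, where the group velocity vanishes.

Without a condition on rays, the closest results concern the Schr\"odinger equation on flat tori \cite{Ja,Ko}, its version on $\R^n$ with periodic control regions \cite{Wu}, and the work \cite{AFM} on scalar dispersion relations with definite Hessian. Higher Bloch bands are in general neither convex nor smooth.

\subsection{Bloch expansion}

We follow the notation of \cite{LY} and refer to \cite{Ku} for the standard facts recalled here. Let $Y:=[0,1]^n$, $Z:=[-\frac12,\frac12)^n$, $e_\xi(x):=e^{2\pi i\xi\cdot x}$ and $D:=\nabla/(2\pi i)$. The symbol $\|\cdot\|$ denotes the $L^2$-norm or the corresponding operator norm. For $\eta\in\R^n$, the operator
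\[
\cL(\eta):=-(\nabla+2\pi i\eta)\cdot A(\nabla+2\pi i\eta)
\]
on the space $L^2_\sharp(Y)$ of periodic functions has eigenvalues $\lambda_0(\eta)\le\lambda_1(\eta)\le\dots$. These Bloch bands are continuous and $\Z^n$-periodic. The Bloch transform
\begin{equation}\label{bloch}
\tilde y(z;\xi):=\sum_{k\in\Z^n}\hat y(\xi+k/\eps)\,e_k(z)
\end{equation}
is unitary from $L^2(\R^n)$ onto $L^2(Z/\eps;L^2_\sharp(Y))$. For $G=\R^n$ it turns $\eps^2L_\eps$ into $\cL(\eps\xi)$.

One has $\lambda_0(\eta)\ge c|\eta|^2$ on $Z$ and $\lambda_1\ge c$. Near $\eta=0$ the eigenvalue $\lambda_0$ is simple, even, analytic and uniformly convex, with an analytic normalized eigenfunction $\Phi_0(\cdot;\eta)$. We set
\[
d(\eta,\mu):=\min_m|\lambda_m(\eta)-\mu| .
\]
The set $\{\eta\in\R^n\,|\,d(\eta,\mu)=0\}$ is the \emph{Fermi surface} at level $\mu$. It is all of $\R^n$ if and only if $\mu$ is an eigenvalue of $-\nabla\cdot A\nabla$ on $L^2(\R^n)$.

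Crossing bands are described by matrices. For a normal matrix $X$, let $\sigma(X)$ be the smallest modulus of an eigenvalue.

\begin{lemma}[Bloch charts]\label{lem:chart}
For every $(\eta_0,\mu_0)$ there are a ball $U$ around $\eta_0$ of radius less than $\frac14$, an open interval $J\ni\mu_0$, an integer $q\ge0$, and maps $V$ and $H$, real analytic near $\overline U$, such that for $\eta\in U$ and $\mu\in J$:
\begin{itemize}
\item[(i)] $V(\eta):\C^q\to H^1_\sharp(Y)$ is an isometry into $L^2_\sharp(Y)$, $H(\eta)$ is a Hermitian $q\times q$ matrix, and $\cL(\eta)V(\eta)=V(\eta)H(\eta)$.
\item[(ii)] On the orthogonal complement of the range of $V(\eta)$, the spectrum of $\cL(\eta)$ has distance at least $c>0$ from $J$.
\item[(iii)] If $q\ge1$, then $d(\eta,\mu)=\sigma(H(\eta)-\mu)$.
\end{itemize}
\end{lemma}

\begin{proof}
This is analytic perturbation theory \cite[Chapter VII]{Kato}. Let $V_0$ be an isometry from $\C^q$ onto $\ker(\cL(\eta_0)-\mu_0)$, and let $\mathsf P(\eta)$ be the Riesz projection of $\cL(\eta)$ for a small circle around $\mu_0$. Take $V=\mathsf PV_0(V_0^*\mathsf PV_0)^{-1/2}$ and $H=V^*\cL V$, and shrink $U$ and $J$.
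\end{proof}

\subsection{Assumptions}

The control time is governed by how long the bands can stay close to one level.

\begin{definition}[Type of the bands]\label{def:type}
Let $W\neq\{0\}$ be a linear subspace of $\R^n$, and let $\Lambda>0$ and $s\ge2$. The bands are \emph{of type $s$ along $W$ below $\Lambda$} if there are $c,\eps_0>0$ such that
\begin{equation}\label{type}
\max_{w\in W,\ |w|\le\eps}d(\eta+w,\mu)\ge c\,\eps^s
\qquad\text{for all }\eta\in\R^n,\ \mu\in[0,\Lambda],\ 0<\eps<\eps_0 .
\end{equation}
\end{definition}

\begin{example}
For a simple band, \eqref{type} requires that at each point some derivative along $W$, of order between $1$ and $s$, is nonzero. A nondegenerate band edge is of type $2$ along $\R^n$. An inflection point of a Fermi curve forces $s\ge3$ along its tangent.
\end{example}

Type $s$ along some line implies type $s$ along $\R^n$. The next proposition shows when the conditions hold.

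\begin{proposition}\label{prop:type}
\begin{itemize}
\item[]
\item[(i)] The bands are of some type $s$ along $\R^n$ below $\Lambda$ if and only if $-\nabla\cdot A\nabla$ has no eigenvalue in $[0,\Lambda]$ on $L^2(\R^n)$.
\item[(ii)] If no Fermi surface at a level in $[0,\Lambda]$ contains a line, then there is one $s$ such that the bands are of type $s$ along all lines below $\Lambda$. Otherwise there is $h\in\Z^n\setminus\{0\}$ such that they are of no type along $\R h$.
\item[(iii)] For every $A$ there is $\Lambda_0>0$ such that the bands are of type $2$ along all lines below $\Lambda_0$. If $n=1$, they are of type $2$ below every $\Lambda$.
\item[(iv)] No Fermi surface contains a line if $A=a\,\mathrm{Id}$ with $a\in W^{2,\infty}$, or if $n=2$ and $A$ is smooth.
\end{itemize}
\end{proposition}

\subsection{Outline and main results}

Let $\Pi_\Lambda$ be the spectral projection of $\eps^2L_\eps$ for the interval $[0,\Lambda]$.

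\begin{definition}[Uniform observability]
We say that $\Obs(\omega,\Lambda,s)$ holds if there are $C,\eps_0>0$ such that for all $0<\eps<\eps_0$ and all $T\ge C\eps^{1-s}$, every solution of \eqref{wave} with $u=0$ and $y=\Pi_\Lambda y$ satisfies
\begin{equation}\label{obs}
\cE^\eps(\mathbf y)\le\frac CT\int_0^T\!\!\int_\omega|\partial_ty|^2\,dx\,dt .
\end{equation}
\end{definition}

By the usual duality \cite{Li}, \eqref{obs} means that every initial state can be steered to $\Pi_\Lambda\mathbf y(T)=0$ with $\int_0^T\|u\|^2dt\le C\cE^\eps(\Pi_\Lambda\mathbf y(0))/T$. By the energy estimate, this cost is optimal up to the constant, even for $\omega=G$.

\begin{theorem}[Arbitrary periodic control regions]\label{thm:per}
Let $G=\R^n$, $\Lambda>0$ and $s\ge2$.
\begin{itemize}
\item[(i)] If the bands are of type $s$ along $\R h$ below $\Lambda$ for every $h\in\Z^n\setminus\{0\}$, then $\Obs(\omega,\Lambda,s)$ holds for every nonempty open $\Z^n$-periodic set $\omega$.
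\item[(ii)] If this condition fails for some $h$, then $\Obs(\omega,\Lambda',s)$ fails for every $\Lambda'>\Lambda$ and every $\omega$ that misses a set $\{x\,|\,h\cdot x\in I+\Z\}$, where $I$ is a nonempty open interval.
\end{itemize}
\end{theorem}

The set $\omega$ may consist of one tiny ball in each unit cube, and $1/\eps$ need not be an integer.

\begin{theorem}[Bounded domains]\label{thm:dom}
Let $G$ be any bounded open set, $\Lambda>0$ and $s\ge2$.
\begin{itemize}
\item[(i)] If the bands are of type $s$ along $\R^n$ below $\Lambda$, then $\Obs(\omega,\Lambda,s)$ holds whenever $G\setminus\omega$ is compact.
\item[(ii)] Otherwise $\Obs(\omega,\Lambda',s)$ fails for every $\Lambda'>\Lambda$ and every $\omega$ that is not dense in $G$.
\end{itemize}
\end{theorem}

Together with Proposition \ref{prop:type}, the two theorems give the following result.

\begin{corollary}
Consider the statement: for every $\Lambda$ there is $s$ such that $\Obs(\omega,\Lambda,s)$ holds for all admissible $\omega$.
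\begin{itemize}
\item[(i)] For nonempty periodic open sets in $\R^n$, it is true if and only if no Fermi surface contains a line.
\item[(ii)] For neighbourhoods of the boundary of a bounded domain, it is true if and only if $-\nabla\cdot A\nabla$ has no eigenvalue on $L^2(\R^n)$.
\item[(iii)] It is true in both geometries for the media in Proposition \ref{prop:type}(iv), and, with $s=2$, for $n=1$.
\end{itemize}
Moreover, $\Obs(\omega,\Lambda_0,2)$ holds in both geometries for every $A$.
\end{corollary}

We now turn to the problem proposed in \cite{LY}. Let $G=\R^n$ and $M\in\N$. Let $p_M$ be the Taylor polynomial of $\lambda_0$ of degree $2M$ at $0$, and set $P_M^\eps(\xi):=\eps^{-2}p_M(\eps\xi)$. Write the Taylor polynomial of $\Phi_0$ of degree $2M-1$ as a finite sum $\sum_ib_i(\eta)\phi_i$, with polynomials $b_i$ and orthonormal $\phi_i\in L^2_\sharp(Y)$.

Fix $\eta_*\in(0,\frac14)$ so small that, for $|\eta|\le2\eta_*$, the eigenvalue $\lambda_0$ is simple and at most $\Lambda_0$, $\Phi_0$ is analytic, $p_M$ is uniformly convex, and $\sum_i|b_i|^2\ge\frac14$. Let $\cX_\eps\subset L^2(\R^n)$ consist of the functions with Fourier support in $\{|\xi|\le\eta_*/\eps\}$, and let $\pi_\eps$ be the orthogonal projection onto $\cX_\eps$. The adaption operator of \cite{LY},
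\[
\cA^\eps v(x):=\int\hat v(\xi)\,\Phi_0(x/\eps;\eps\xi)\,e_\xi(x)\,d\xi,
\]
is an isometry from $\cX_\eps$ into $L^2(\R^n)$.

The control is localized by a smooth $\Z^n$-periodic function $\chi$ and by $\vartheta_T(t):=\vartheta(t/T)$, where $\vartheta\in C_c^\infty(0,1)$. Both functions are real and not identically zero. For $\kappa>0$ and $\mathbf y_0,\mathbf y_d\in\cX_\eps\times\cX_\eps$ we consider
\begin{equation}\tag{$\mathrm P_\eps$}\label{P}\left\{
\begin{aligned}
\min\quad&\cE^\eps(\mathbf y(T)-\cA^\eps\mathbf y_d)+\frac{\kappa T}2\int_0^T\|u\|^2dt\\
\text{s.t.}\quad&\partial_t^2y+L_\eps y+y=\vartheta_T\chi u,\qquad\mathbf y(0)=\cA^\eps\mathbf y_0 .
\end{aligned}\right.
\end{equation}
Neither the cost nor the equation contains a frequency filter. The factor $T$ makes the two terms comparable for $\kappa=1$.

\begin{definition}[High-order effective optimal control problem]
Let $\cE_M(v_0,v_1):=\|v_1\|^2+\langle(1+P_M^\eps(D))v_0,v_0\rangle$. The effective problem for the controls $(u_i)_i$ and a state $v(t)\in\cX_\eps$ is
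\begin{equation}\tag{$\mathrm P_M^*$}\label{PM}\left\{
\begin{aligned}
\min\quad&\cE_M(\mathbf v(T)-\mathbf y_d)+\frac{\kappa T}2\sum_i\int_0^T\|u_i\|^2dt\\
\textnormal{s.t.}\quad&\partial_t^2v+P_M^\eps(D)v+v=\vartheta_T\,\pi_\eps\sum_i\bar b_i(\eps D)(\chi u_i),\qquad\mathbf v(0)=\mathbf y_0 .
\end{aligned}\right.
\end{equation}
\end{definition}

No oscillating coefficient occurs in \eqref{PM}.

\begin{theorem}[Approximation of the optimal control]\label{thm:opt}
Let $A$ be bounded and measurable as above, and let $r\ge2M+1$ be an integer. There are $C,\eps_0>0$ such that the following holds for all $0<\eps<\eps_0$, $T\ge C/\eps$ and $\kappa>0$. The problems \eqref{P} and \eqref{PM} have unique optimal controls $u_\eps^*$ and $(u_i^*)_i$, and
\begin{equation}\label{opt}
T^{1/2}\Big\|u_\eps^*-\sum_i\phi_i(\cdot/\eps)\,u_i^*\Big\|_{L^2((0,T)\times\R^n)}
\le C\big(\eps^{2M}T+\eps^r\kappa^{-1/2}\big)\,\mathcal N_r ,
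\end{equation}
where $\mathcal N_r:=\|\mathbf y_0\|_{H^{r+1}\times H^r}+\|\mathbf y_d\|_{H^{r+1}\times H^r}$.
\end{theorem}

By the energy estimate, the control $\sum_i\phi_i(\cdot/\eps)u_i^*$, inserted into the original equation, reproduces the optimal state on all of $[0,T]$ with the same error in the energy norm. The orders $M$ and $r$ are arbitrary. For smooth data, every polynomial horizon and every polynomially small $\kappa$ are therefore covered, with any polynomial accuracy.

The proof of Theorem \ref{thm:per} has two steps. First, frequency sets without high-dimensional additive cubes can be observed from any open set. Second, a cube close to a Fermi surface forces a whole segment to be close to it. The second step, Lemma \ref{lem:cube}, is the main new ingredient. It needs no curvature and is not affected by crossings.

Sections \ref{sec:per} and \ref{sec:dom} prove part (i) of Theorems \ref{thm:per} and \ref{thm:dom}. Section \ref{sec:sharp} proves part (ii) of both theorems and Proposition \ref{prop:type}. Section \ref{sec:opt} proves Theorem \ref{thm:opt}. Throughout, $\eps$ is sufficiently small, and constants do not depend on $\eps,\eta,\mu,T,\kappa$.

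\section{Control from a periodic region}\label{sec:per}

\subsection{Reduction to spectral windows}

The following lemma is a form of the resolvent criterion of \cite{BZ,Mil}.

\begin{lemma}\label{lem:window}
Let $\Omega\ge1$ be a bounded self-adjoint operator on a Hilbert space, let $B$ be a bounded operator from this space into another one, and let $0<\varrho<1$. Assume $\|Bv\|\ge\gamma\|v\|$, with $\gamma>0$, whenever the $\Omega$-spectrum of $v$ lies in an interval of length $2\varrho$. Then, for $T\ge C/\varrho$ and all $a_\pm$,
\[
\|a_+\|^2+\|a_-\|^2\le\frac CT\int_0^T\vartheta_T^2\,\big\|B(e^{it\Omega}a_++e^{-it\Omega}a_-)\big\|^2dt .
\]
The constant depends only on $\gamma$, $\vartheta$ and a bound for $\|B\|$.
\end{lemma}

\begin{proof}
Set $a=(a_+,a_-)$, $\cG=\operatorname{diag}(\Omega,-\Omega)$ and $\cB a=B(a_++a_-)$. For $\tau\in\R$ split $a=a'+a''$, where $a'$ is the spectral part of $a$ in $[\tau-\varrho,\tau+\varrho]$. Since $\varrho<1$, at most one component of $a'$ is nonzero. Hence $\|\cB a'\|\ge\gamma\|a'\|$. Also $\|a''\|\le\varrho^{-1}\|(\cG-\tau)a\|$. Therefore
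\[
\|a\|^2\le C\|\cB a\|^2+C\varrho^{-2}\|(\cG-\tau)a\|^2 .
\]
We apply this to the Fourier transform in time of $\vartheta_Te^{it\cG}a$ and integrate in $\tau$. Parseval's identity gives
\[
T\|\vartheta\|^2\|a\|^2\le C\int_0^T\vartheta_T^2\|\cB e^{it\cG}a\|^2dt+C\varrho^{-2}T^{-1}\|\vartheta'\|^2\|a\|^2 .
\]
For $T\ge C/\varrho$ the last term is absorbed.
\end{proof}

Take $\Omega=(1+L_\eps)^{1/2}$ on the range of $\Pi_\Lambda$, and $B=1_\omega$. Free waves satisfy $\partial_ty=e^{it\Omega}a_++e^{-it\Omega}a_-$ with $\cE^\eps(\mathbf y)=2\|a\|^2$. Since $\Omega\le C/\eps$, a spectral interval of length $2\varrho$ for $\Omega$ corresponds to one of length at most $C\eps\varrho$ for $\eps^2L_\eps$. Thus $\Obs(\omega,\Lambda,s)$ follows if, for some $c_0,\gamma>0$ and all $\mu\in[0,\Lambda]$,
\begin{equation}\label{W}
\|y\|_{L^2(\omega)}\ge\gamma\|y\|
\quad\text{whenever the $\eps^2L_\eps$-spectrum of $y$ lies in }[\mu-c_0\eps^s,\mu+c_0\eps^s].
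\end{equation}

We fix finitely many charts. For a ball $U$ as in Lemma \ref{lem:chart}, let $U'$ be the concentric ball of half the radius. By compactness, finitely many intervals $J$ cover $[0,\Lambda]$ in such a way that each $J$ comes with finitely many charts whose balls $U'$ cover $\overline Z$.

We extend each $H$ from $U$ to a smooth, compactly supported Hermitian function on $\R^n$. With a fixed integer $N\ge s$, define
\begin{equation}\label{taylor}
X(\theta)=X_{\eta,\mu}(\theta):=\sum_{|\alpha|\le N}\frac{\partial^\alpha H(\eta)}{\alpha!}(\eps\theta)^\alpha-\mu .
\end{equation}
Then $|H(\eta+\eps\theta)-\mu-X(\theta)|\le C|\eps\theta|^{N+1}$ for all $\theta$. In particular, if $q\ge1$, $\eta\in U'$, $\mu\in J$, and $\theta$ ranges in a bounded set,
\begin{equation}\label{weyl}
|d(\eta+\eps\theta,\mu)-\sigma(X(\theta))|\le C\eps^{s+1}.
\end{equation}
We will also use that every normal matrix satisfies, with the operator norm,
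\begin{equation}\label{detadj}
|\det X|=\sigma(X)\,|\adj X| .
\end{equation}

\subsection{Frequency sets without cubes}

An \emph{$\ell$-cube} with edges $h_1,\dots,h_\ell\in\Z^n\setminus\{0\}$ is a set $\{k+h_I\,|\,I\subset\{1,\dots,\ell\}\}$, where $k\in\Z^n$ and $h_I:=\sum_{i\in I}h_i$. The edges may be dependent or equal. A $0$-cube is a point.

The next proposition belongs to the theory of lacunary series. The argument with unions is Kahane's \cite{Ka}, as used in \cite{Ja,Ko}. The role of cubes was recognized by Miheev \cite{Mi} and Hare \cite{Ha}. We need a uniform version in which only short edges are excluded, and we give its proof.

\begin{proposition}\label{prop:kahane}
Let $\omega$ be nonempty, open and periodic, and let $\ell\in\N_0$. There are $R,\gamma>0$ with the following property. If $S\subset\Z^n$ contains no $\ell$-cube with edges of length at most $R$, then every $f=\sum_{k\in S}c_ke_k\in L^2_\sharp(Y)$ satisfies $\|f\|_{L^2(\omega\cap Y)}\ge\gamma\|f\|_{L^2(Y)}$.
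\end{proposition}

\begin{proof}
Say that $S$ has property $K(\rho,C)$ if for each $k\in\Z^n$ there is a complex measure $\nu_k$, supported in $\overline B_\rho$ and of total variation at most $C$, with
\[
\hat\nu_k(k)=1,\qquad\hat\nu_k=0\ \text{ on }S\setminus\{k\}.
\]
If $S_1$ and $S_2$ have $K(\rho_1,C_1)$ and $K(\rho_2,C_2)$, then convolution shows that $S_1\cup S_2$ has $K(\rho_1+\rho_2,C_1C_2)$.

\emph{Step 1: for $0<\rho<1$ there are $R,C$ such that $K(\rho,C)$ holds if distinct points of $S$ have distance greater than $R$.}
Take $\phi\in C_c^\infty(B_{\rho/2})$ with $\int\phi=1$, and choose $R\ge1$ with $\sum_{l\in\Z^n,|l|>R/2}|\hat\phi(l)|\le\frac12$. Given $k$, let $S':=\{k\}\cup\{l\in S\,|\,|l-k|>R/2\}$. The matrix $(\hat\phi(l-l'))_{l,l'\in S'}$ differs from the identity by at most $\frac12$ on $\ell^1(S')$. Hence there are $\beta_l$ with $\sum|\beta_l|\le2$ such that $\nu=\phi\sum_{l\in S'}\beta_le_l$ satisfies $\hat\nu(k)=1$ and $\hat\nu=0$ on $S'\setminus\{k\}$.

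At most one point $l_0$ of $S$ lies outside $S'$. If there is one, we convolve $\nu$ with
\[
\frac{\delta_0-e^{2\pi il_0\cdot x_*}\delta_{x_*}}{1-e^{-\pi i\rho}},\qquad x_*:=\frac{\rho\,(k-l_0)}{2|k-l_0|^2}.
\]
This measure is supported in $\overline B_{\rho/2}$, and its Fourier transform is $1$ at $k$ and $0$ at $l_0$.

\emph{Step 2: for all $\ell$ and $0<\rho<1$ there are $R,C$ such that $K(\rho,C)$ holds if $S$ contains no $\ell$-cube with edges of length at most $R$.}
For $\ell=0$ the set is empty and $\nu_k=\delta_0$ works. Assume the claim for $\ell-1$. Let $R_1$ be given by Step 1 for $\rho/2$, and let $N_1$ be the number of $h\in\Z^n$ with $0<|h|\le R_1$. Let $R_2$ be given by the induction hypothesis for $\rho/(2N_1)$, and set $R:=\max(R_1,R_2)$.

For $0<|h|\le R_1$, the set $S_h:=S\cap(S-h)$ contains no $(\ell-1)$-cube with edges of length at most $R_2$. Indeed, adding the edge $h$ would give an $\ell$-cube in $S$. Step 1 applies to $S\setminus\bigcup_hS_h$. Taking the union of these $N_1+1$ sets proves the claim.

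\emph{Step 3.} Choose $\rho<1$ with $B_{2\rho}(x_0)\subset\omega$, and take $R$ from Step 2 and $\phi$ as in Step 1. For $k\in S$, the function $\psi_k:=\nu_k*(\phi e_k)$ is supported in $B_{2\rho}$ and satisfies $f*\psi_k=c_ke_k$. Let $g_l$ be the Fourier coefficients of $1_\omega f$. Then
\[
|c_k|=|(1_\omega f)*\psi_k(x_0)|\le C\sum_{l\in\Z^n}|g_l|\,|\hat\phi(l-k)| .
\]
Young's inequality gives $\|(c_k)\|_{\ell^2}\le C\|(g_l)\|_{\ell^2}$, which is the assertion.
\end{proof}

\subsection{Cubes near a Fermi surface}

\begin{lemma}[From cubes to segments]\label{lem:cube}
Let $\mathcal P$ be the space of complex polynomials on $\R^n$ of degree at most $N'$, and let $\ell=\dim\mathcal P$. For all $h_1,\dots,h_\ell\in\Z^n\setminus\{0\}$ there are $h\in\{h_1,\dots,h_\ell\}$ and $C\ge1$ with the following property. Let $X$ be a Hermitian $q\times q$ matrix polynomial of degree at most $N$, where $qN\le N'$, and let $\delta>0$. If $\sigma(X(h_I))\le\delta$ for all $I\subset\{1,\dots,\ell\}$, then for some $I_0$
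\[
\sigma(X(h_{I_0}+th))\le C\delta\qquad\text{for all }|t|\le1/C .
\]
\end{lemma}

\begin{proof}
Let $\ev_\theta\in\mathcal P^*$ be evaluation at $\theta$, and set
\[
E_j:=\operatorname{span}\{\ev_{h_I}\,|\,I\subset\{1,\dots,j\}\}.
\]
These spaces increase, $\dim E_0=1$ and $\dim E_\ell\le\ell$. Hence $E_{j+1}=E_j$ for some $j<\ell$. Put $h:=h_{j+1}$. From now on, $I\subset\{1,\dots,j\}$.

The transpose of the translation by $h$ maps $\ev_\theta$ to $\ev_{\theta+h}$. It therefore maps $E_j$ into $E_{j+1}=E_j$. By iteration, $\ev_{h_I+th}\in E_j$ for all $t\in\N$. Since the dependence on $t$ is polynomial, the same holds for all $t\in\R$. Consequently
\begin{equation}\label{extrap}
\max_I\max_{|t|\le1}|p(h_I+th)|\le C\max_I|p(h_I)|\qquad\text{for all }p\in\mathcal P,
\end{equation}
and likewise for matrices with entries in $\mathcal P$.

Let $P:=\det(X+i\delta)$ and $Q:=\adj(X+i\delta)$. Then $Q$ vanishes nowhere, and by \eqref{detadj}
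\begin{equation}\label{PQ}
|P|=(\sigma(X)^2+\delta^2)^{1/2}\,|Q| .
\end{equation}
Choose $I_0$ such that $\beta:=|Q(h_{I_0})|$ is maximal. Then $|P(h_I)|\le2\delta\beta$ for all $I$. By \eqref{extrap}, we have $|P|\le C\delta\beta$ and $|Q|\le C\beta$ at the points $h_{I_0}+th$ with $|t|\le1$. Since $Q$ has bounded degree, its derivative in $t$ is also at most $C\beta$ there. Thus $|Q|\ge\beta/2$ for $|t|\le1/C$, and \eqref{PQ} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:per}(i)]
Let $N'$ be the largest value of $qN$ over the charts, and let $\ell$ be as in Lemma \ref{lem:cube}. Take $R$ and $\gamma$ from Proposition \ref{prop:kahane}. Let $y$ be as in \eqref{W}, with $c_0$ still to be chosen.

The Bloch transform $\tilde y(\cdot;\xi)$ vanishes unless $d(\eps\xi,\mu)\le c_0\eps^s$. By \eqref{bloch} and the periodicity of $d$, the same is true of $\hat y(\xi)$ for $\xi\in\R^n$. Hence, for $\xi\in Z$, the periodic function $f_\xi:=\sum_k\hat y(\xi+k)e_k$ has its frequencies in
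\[
S_\xi:=\{k\in\Z^n\,|\,d(\eps(\xi+k),\mu)\le c_0\eps^s\}.
\]

Suppose that $S_\xi$ contains an $\ell$-cube with base point $k$ and edges of length at most $R$. Modulo $\Z^n$, the point $\eta=\eps(\xi+k)$ lies in the ball $U'$ of a chart with $\mu\in J$. By Lemma \ref{lem:chart}(ii), this chart has $q\ge1$. By \eqref{weyl}, $\sigma(X(h_I))\le2c_0\eps^s$ for all $I$ if $\eps$ is small. Lemma \ref{lem:cube} and \eqref{weyl} give
\[
d(\eta+\eps h_{I_0}+\eps th,\mu)\le Cc_0\eps^s+C\eps^{s+1}\qquad\text{for }|t|\le1/C .
\]
Only finitely many systems of edges occur, so $C$ is uniform and does not depend on $c_0$. For small $c_0$ and $\eps$, this contradicts \eqref{type} along $\R h$.

Proposition \ref{prop:kahane} therefore applies to every $f_\xi$. Since $\omega$ is periodic,
\[
\|y\|^2_{L^2(\omega)}=\int_Z\|f_\xi\|^2_{L^2(\omega\cap Y)}\,d\xi\ge\gamma^2\int_Z\|f_\xi\|^2_{L^2(Y)}\,d\xi=\gamma^2\|y\|^2 .
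\]
This is \eqref{W}.
\end{proof}

\begin{remark}\label{rem:symbol}
Only the Fourier support of $y$ was used. The proof also applies with $q=1$, $H=p_M$ and $s=2$, since uniform convexity gives \eqref{type} by a second difference. Thus $\|v\|_{L^2(\omega)}\ge\gamma\|v\|$ for all $v\in\cX_\eps$ with Fourier support in a set $\{|p_M(\eps\xi)-\mu|\le c_0\eps^2\}$.
\end{remark}

\section{Control in a bounded domain}\label{sec:dom}

Multiplying by a cut-off function produces an error of order $\eps$, which is much larger than the window $\eps^s$. We therefore need an estimate that uses the equation only where the cut-off is constant. We write $\bL$ for the operator $\eps^2L_\eps$ on $\R^n$.

\subsection{Adaption in a chart}

For a chart and $\psi\in C_c^\infty(U';[0,1])$, define for $w\in L^2(\R^n;\C^q)$
\[
\cA w(x):=\int\psi(\eps\xi)\,\big(V(\eps\xi)\hat w(\xi)\big)(x/\eps)\,e_\xi(x)\,d\xi .
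\]

\begin{lemma}\label{lem:adapt}
One has $\|\cA w\|=\|\psi(\eps D)w\|$ and $\bL\cA=\cA H(\eps D)$. If $O,O'\subset\R^n$ have distance at least $\rho>0$, then for every $m$
\begin{equation}\label{local}
\|1_O\,\cA\,1_{O'}\|+\|1_O\,\eps\nabla\cA\,1_{O'}\|\le C_{m,\rho}\,\eps^m .
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from the Bloch transform. The kernel of $\cA$ is
\[
\eps^{-n}\int\psi(\eta)V(\eta)(x/\eps)\,e^{2\pi i\eta\cdot(x-x')/\eps}d\eta .
\]
Integration by parts in $\eta$ bounds it by $b(x/\eps)\,\eps^{-n}(1+|x-x'|/\eps)^{-m-n-1}$ with some $b\in L^2_\sharp(Y)$. For $x\in O$ and $w$ supported in $O'$ we obtain
\[
|\cA w(x)|\le C\eps^m\,b(x/\eps)\,g(x),\qquad g:=\eps^{-n}(1+|\cdot|/\eps)^{-n-1}*|w| .
\]
The function $g$ varies by a bounded factor on each $\eps$-cell. Hence $\|b(\cdot/\eps)g\|\le C\|g\|\le C\|w\|$. For $\eps\nabla\cA$, replace $V$ by $(\nabla+2\pi i\eta)V$.
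\end{proof}

For a polynomial $P$ let $[P]:=\max_{|\theta|\le1}|P(\theta)|$. We use H\"ormander's inequality \cite{Ho}: if $P$ has degree at most $N'$ and $v\in C_c^\infty(B_R)$, then $\|(\partial^\alpha P)(D)v\|\le C\|P(D)v\|$ for all $\alpha$, with $C=C(n,N',R)$. Taylor's formula gives $[P]\le C(1+|\theta|)^{N'}\sum_\alpha|\partial^\alpha P(\theta)|$ for all $\theta$. Applying H\"ormander's inequality to the derivatives of $v$, we conclude that
\begin{equation}\label{hor}
[P]\,\|v\|\le C\|P(D)v\|_{H^{N'}}\qquad\text{for }v\in C_c^\infty(B_R).
\end{equation}

\subsection{The interior estimate}

\begin{proof}[Proof of Theorem \ref{thm:dom}(i)]
We may assume $K_0:=G\setminus\omega\ne\emptyset$. Set $K_j:=K_0+\overline B_{j\rho}$, where $\rho>0$ is so small that $K_7\subset G$. Let $y$ be as in \eqref{W}, with $\|y\|=1$ and $c_0\le1$. Then $f:=(\eps^2L_\eps-\mu)y$ satisfies $\|f\|\le c_0\eps^s$, and $\|\eps\nabla y\|\le C$. No constant below depends on $c_0$.

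\emph{Step 1: reduction to a system with constant coefficients.}
Take $\zeta_0\in C_c^\infty(G;[0,1])$ with $\zeta_0=1$ near $K_6$, and set $v:=\zeta_0y\in H^1(\R^n)$. For all $\varphi\in H^1(\R^n)$,
\begin{equation}\label{cut}
\int\eps^2A^\eps\nabla v\cdot\nabla\bar\varphi-\mu v\bar\varphi
=\int\zeta_0f\bar\varphi+\eps^2\int A^\eps\nabla\zeta_0\cdot(y\nabla\bar\varphi-\bar\varphi\nabla y).
\end{equation}
Hence $\|(1+\bL)^{-1/2}(\bL-\mu)v\|\le C\eps$. So the part of $v$ with $\bL$-spectrum outside a fixed neighbourhood of $\mu$ is $O(\eps)$.

Take the charts that belong to an interval $J\ni\mu$, and cut-offs $\psi_i$ with $\sum_i\sum_{k\in\Z^n}\psi_i(\eta+k)^2=1$. Let $\cA_i$ be the corresponding operators. Lemma \ref{lem:chart}(ii) gives
\begin{equation}\label{sum}
\|v\|^2\le\sum_i\|\cA_i^*v\|^2+C\eps^2 .
\end{equation}
Fix a chart with $q\ge1$, and put $w:=\cA^*v$ and $F:=(H(\eps D)-\mu)w$. Note that $\|w\|\le1$. We test \eqref{cut} with $\varphi=\cA g$, where $g$ is supported in $K_5$. The left-hand side is $\langle F,g\rangle$. By \eqref{local}, the last integral contributes $O(\eps^{s+1})\|g\|$. This proves the first of the bounds
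\begin{equation}\label{Fw}
\|F\|_{L^2(K_5)}\le c_0\eps^s+C\eps^{s+1},\qquad
\|w\|_{L^2(\R^n\setminus K_1)}\le\|y\|_{L^2(\omega)}+C\eps .
\end{equation}
The second follows from \eqref{local} after splitting $v=1_{K_0}v+1_\omega v$.

\emph{Step 2: localization in frequency.}
Take $\phi\in C_c^\infty(B_\rho)$ with $\|\phi\|=1$. For $g\in L^2$ write $g_\xi:=\phi*(e_{-\xi}g)$. Parseval's identity in $\xi$ gives, for every measurable $O$,
\begin{equation}\label{stft}
\int\|g_\xi\|^2d\xi=\|g\|^2,\qquad
\int\|g_\xi\|^2_{H^m(O)}\,d\xi\le C_m\|g\|^2_{L^2(O+B_\rho)} .
\end{equation}
Here $\|\cdot\|_{H^m(O)}$ collects the $L^2(O)$-norms of the derivatives up to order $m$.

Let $\eps\xi\in U'$, and let $X=X_{\eps\xi,\mu}$ be the polynomial \eqref{taylor}. Since $\hat w_\xi(\theta)=\hat\phi(\theta)\hat w(\xi+\theta)$, we have
\[
X(D)w_\xi=F_\xi+r_\xi,\qquad|\hat r_\xi(\theta)|\le C|\eps\theta|^{N+1}|\hat\phi(\theta)|\,|\hat w(\xi+\theta)| .
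\]
In particular $\int_{U'/\eps}\|r_\xi\|^2_{H^m}d\xi\le C_m\eps^{2s+2}$.

\emph{Step 3: use of the type condition.}
Let $P:=\det X$ and $Q:=\adj X$. Both have degree at most $N'=qN$. We claim that
\begin{equation}\label{QP}
P\not\equiv0\qquad\text{and}\qquad[Q]\le C\eps^{-s}[P].
\end{equation}
Choose $|\theta_0|\le1$ with $|Q(\theta_0)|=[Q]$. Then $|Q|\ge[Q]/2$ on a ball around $\theta_0$ whose radius $\rho_0\le1$ depends only on $n,q,N$. By \eqref{type}, with $\rho_0\eps$ in place of $\eps$, and by \eqref{weyl}, this ball contains a point where $\sigma(X)\ge c\eps^s$. At that point $P\ne0$, and $|P|\ge c\eps^s[Q]/2$ by \eqref{detadj}. This proves \eqref{QP}.

\emph{Step 4: conclusion.}
Take $\zeta\in C_c^\infty(\R^n;[0,1])$ with support in $K_4$ and $\zeta=1$ on $K_3$. We have $P(D)w_\xi=Q(D)(F_\xi+r_\xi)$. Apply \eqref{hor} to the components of $\zeta w_\xi$. The product rule gives
\[
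[P]\,\|\zeta w_\xi\|\le C[Q]\,\|F_\xi+r_\xi\|_{H^{2N'}(K_4)}+C[P]\,\|w_\xi\|_{H^{2N'}(\R^n\setminus K_2)} .
\]
With \eqref{QP} it follows that
\[
\|w_\xi\|\le C\eps^{-s}\|F_\xi+r_\xi\|_{H^{2N'}(K_4)}+C\|w_\xi\|_{H^{2N'}(\R^n\setminus K_2)} .
\]
We square this and integrate over $U'/\eps$. The remaining $\xi$ contribute $O(\eps^2)$ to $\int\|w_\xi\|^2d\xi$, because $\hat w$ is supported in $\eps^{-1}\supp\psi$ and $\hat\phi$ decays rapidly. Now \eqref{stft} and \eqref{Fw} give $\|w\|\le C(c_0+\eps+\|y\|_{L^2(\omega)})$. By \eqref{sum},
\[
1\le\|v\|+\|y\|_{L^2(\omega)}\le C\big(c_0+\eps+\|y\|_{L^2(\omega)}\big).
\]
For small $c_0$ and $\eps$, this is \eqref{W}.
\end{proof}

\section{The sharp control time}\label{sec:sharp}

\subsection{Verification of the type condition}

\begin{proof}[Proof of Proposition \ref{prop:type}]
(i) and (ii). If a Fermi surface at a level in $[0,\Lambda]$ contains $\eta_0+W$, then \eqref{type} fails for every $s$.

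Suppose instead that the Fermi surface at level $\mu_0$ does not contain $\eta_0+W$. The set $\{w\in W\,|\,d(\eta_0+w,\mu_0)=0\}$ is locally the zero set of the analytic function $\det(H-\mu_0)$. Its interior in $W$ is therefore closed, and hence empty. So, in a chart at $(\eta_0,\mu_0)$ with $q\ge1$, there are a unit vector $v\in W$ and $j\ge1$ with $\partial_v^j\det(H-\mu_0)(\eta_0)\ne0$. This persists for nearby $(\eta,\mu,v)$. A finite difference of order $j$ gives
\[
\max_{|t|\le\eps}|\det(H(\eta+tv)-\mu)|\ge c\eps^j,
\]
and $|\det(H-\mu)|\le Cd$. If $q=0$, then $d\ge c$ nearby.

Compactness in $(\eta,\mu)$ now proves (i). Compactness in $(\eta,\mu,v)$ proves the first part of (ii). Finally, Fermi surfaces are closed and periodic. If one contains $\eta+\R v$, then by Kronecker's theorem it contains $\eta+W'$, where $W'$ is the smallest rational subspace containing $v$. In particular it contains a line with direction in $\Z^n\setminus\{0\}$.

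(iii). Let $\mu\le\Lambda_0$ with $\Lambda_0$ small. Then either $d(\eta,\mu)\ge c$, or $\eta$ is so close to $\Z^n$ that, nearby, $d=|\lambda_0-\mu|$ and $\lambda_0$ is uniformly convex. A second difference gives \eqref{type} with $s=2$.

For $n=1$, the number $\mu$ is an eigenvalue of $\cL(\eta)$ if and only if $\Delta(\mu)=2\cos2\pi\eta$, where $\Delta$ is the entire Floquet discriminant. Hence $|\Delta(\mu)-2\cos2\pi\eta|\le Cd(\eta,\mu)$ for $\mu\in[0,\Lambda]$. The first and second derivatives of the cosine have no common zero. This gives type $2$.

(iv). We use Thomas' argument \cite{Th}. Suppose that a Fermi surface contains a line. As shown above, it then contains some $\eta+\R h$ with $h\in\Z^n\setminus\{0\}$. By the analytic Fredholm theorem, $\cL(\eta+\tau h)-\mu$ has a kernel for every $\tau\in\C$. Thus $-\nabla\cdot A\nabla y=\mu y$ has a solution $y\ne0$ with $y(x+k)=e_{\eta+\tau h}(k)\,y(x)$ for all $k\in\Z^n$.

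In the planar case we first pass to periodic isothermal coordinates, as in \cite{KL}. By uniformization of the torus, there is a diffeomorphism that commutes with integer translations and turns $A$ into $aA_0$. Here $a>0$ is smooth and $A_0$ is constant and positive definite. In the isotropic case let $A_0=\mathrm{Id}$.

In both cases $\sqrt a\,y$ is annihilated by $-\nabla\cdot A_0\nabla+b$, where $b$ is bounded, periodic and independent of $\tau$. With $\mathfrak q(\xi):=\xi\cdot A_0\xi$, a Fourier expansion gives
\begin{equation}\label{thomas}
4\pi^2\inf_{k\in\Z^n}|\mathfrak q(k+\eta+\tau h)|\le\|b\|_{L^\infty}\qquad\text{for all }\tau\in\C .
\end{equation}

If $A_0=\mathrm{Id}$, choose $\operatorname{Re}\tau$ with $(\eta+h\operatorname{Re}\tau)\cdot h=\frac12$. Then $\operatorname{Im}\mathfrak q=(2k\cdot h+1)\operatorname{Im}\tau$. This contradicts \eqref{thomas} for large $\operatorname{Im}\tau$.

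If $n=2$, then $\mathfrak q(k+\eta+\tau h)=\mathfrak q(h)(\tau-\tau_k)(\tau-\bar\tau_k)$, where the $\tau_k$ form a translated lattice in $\C$. There are $\tau$ with arbitrarily large imaginary part and distance at least $c$ from all $\tau_k$ and $\bar\tau_k$. For each $k$, one of the two factors has modulus at least $\operatorname{Im}\tau$. This again contradicts \eqref{thomas}.
\end{proof}

\subsection{Necessity of the type condition}

\begin{proof}[Proof of Theorems \ref{thm:per}(ii) and \ref{thm:dom}(ii)]
Let $W=\R h$ or $W=\R^n$, respectively. Along a sequence $\eps\to0$ there are $\eta\to\eta_0$ and $\mu\to\mu_0\le\Lambda$ with $d(\eta+\eps\theta,\mu)=o(\eps^s)$, uniformly for $\theta\in W$ with $|\theta|\le1$. Since $s\ge2$, Proposition \ref{prop:type}(iii) shows that $\mu_0>0$.

Take a chart at $(\eta_0,\mu_0)$ and the polynomial $X$ from \eqref{taylor}. By \eqref{weyl}, there is $\delta$ with $\eps^{s+1}\le\delta=o(\eps^s)$ such that $\sigma(X)\le\delta$ on the unit ball of $W$. In this proof, $[\,\cdot\,]$ is the maximum over that ball.

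Let $P=\det(X+i\delta)$ and $Q=\adj(X+i\delta)$. By \eqref{PQ}, $[P]\le2\delta[Q]$. Let $p$ be the largest column of $Q|_W$, normalized by $[p]=1$. Since $(X+i\delta)Q=P\,\mathrm{Id}$, we obtain $[Xp]\le C\delta$.

We now construct an envelope $g$. If $W=\R^n$, take $0\ne\varphi\in C_c^\infty(G\setminus\overline\omega)$ and set $g:=p(D)\varphi$. If $W=\R h$, take $\varphi(x)=\varphi_0(h\cdot x)$, where $\varphi_0\ne0$ is smooth, $1$-periodic, supported in $I+\Z$, and zero on some interval. The spectrum of $\varphi$ lies in $W$, and we set
\[
g(x):=\delta^{n/2}\zeta(\delta x)\,p(D)\varphi(x)\qquad\text{with a fixed }0\ne\zeta\in C_c^\infty(\R^n).
\]
In both cases the map $p\mapsto p(D)\varphi$ is injective on polynomials on $W$, and the degree of $p$ is bounded. Therefore
\[
\|g\|\ge c,\qquad\|g\|_{H^m}\le C_m,\qquad\|X(D)g\|\le C\delta .
\]
Moreover $\supp g\subset\supp\varphi$, and this set has positive distance from $\omega$.

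Let $\psi=1$ near $\eta_0$ and $y:=\cA(e_{\eta/\eps}g)$. By Lemma \ref{lem:adapt},
\[
c\le\|y\|\le C,\qquad\|(\bL-\mu)y\|\le C\delta .
\]
By the same lemma, $y$ and $\eps\nabla y$ are $O(\eps^{s+1})$ in $L^2$ outside any fixed neighbourhood of $\supp\varphi$. For bounded $G$ we multiply $y$ by a cut-off in $C_c^\infty(G)$ that equals $1$ near $\supp\varphi$, and use the identity \eqref{cut}. In both geometries we obtain
\[
\|(1+\eps^2L_\eps)^{-1/2}(\eps^2L_\eps-\mu)y\|\le C\delta,\qquad\|y\|_{L^2(\omega)}\to0 .
\]

Set $\delta':=(\delta\eps^s)^{1/2}$, and let $a$ be the spectral part of $y$ for $\eps^2L_\eps$ in $[\mu-\delta',\mu+\delta']$. Then $\|a-y\|\le C\delta/\delta'\to0$ and $a=\Pi_{\Lambda'}a$. Since $\mu_0>0$, the spectrum of $a$ for $\Omega=(1+L_\eps)^{1/2}$ lies in an interval of length $C\delta'/\eps$. The free wave with velocity $e^{it\Omega}a$ has energy $2\|a\|^2\ge c$. On the other hand,
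\[
\|e^{it\Omega}a\|_{L^2(\omega)}\le\|a\|_{L^2(\omega)}+Ct\delta'/\eps\to0
\]
uniformly for $0\le t\le C_1\eps^{1-s}$, whatever $C_1$ is. Thus \eqref{obs} fails.
\end{proof}

\begin{remark}
For $n\ge2$ and $\omega$ as in Theorem \ref{thm:per}(ii), the time $1/\eps$ cannot be shortened in any medium. Indeed, there are small $\eta_0\ne0$ with $h\cdot\nabla\lambda_0(\eta_0)=0$. The construction above then works with $\delta=C\eps^2$. If $T=o(1/\eps)$, choosing $\delta\ll\delta'\ll\eps/(1+T)$ shows that \eqref{obs} fails.
\end{remark}

\section{The effective optimal control problem}\label{sec:opt}

\subsection{Reformulation and well-posedness}

On $\cX_\eps$ define $\Omega:=(1+\eps^{-2}\lambda_0(\eps D))^{1/2}$ and $\Omega_M:=(1+P_M^\eps(D))^{1/2}$. Both symbols are comparable to $1+|\xi|$, and
\begin{equation}\label{disp}
|\Omega(\xi)-\Omega_M(\xi)|\le C\eps^{2M}(1+|\xi|)^{2M+1}.
\end{equation}
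On $L^2(\R^n)$ let $\Omega_\eps:=(1+L_\eps)^{1/2}$, so that $\Omega_\eps\cA^\eps=\cA^\eps\Omega$. Define $\cG,\cG_M,\cG_\eps$ from these operators as in Lemma \ref{lem:window}. For $a=(a_+,a_-)$ set
\begin{align*}
R_\eps(t)a&:=\chi\,(e^{it\Omega_\eps}a_++e^{-it\Omega_\eps}a_-),
&\Gamma_\eps&:=\frac1T\int_0^T\vartheta_T^2R_\eps^*R_\eps\,dt,\\
R_M(t)a&:=\big(\chi\,b_i(\eps D)(e^{it\Omega_M}a_++e^{-it\Omega_M}a_-)\big)_i,
&\Gamma_M&:=\frac1T\int_0^T\vartheta_T^2R_M^*R_M\,dt .
\end{align*}

The vector $\mathbf z=(\partial_ty+i\Omega_\eps y,\partial_ty-i\Omega_\eps y)$ satisfies $\|\mathbf z\|^2=2\cE^\eps(\mathbf y)$. The state equation becomes $\partial_t(e^{-it\cG_\eps}\mathbf z)=\vartheta_TR_\eps^*u$. Hence twice the cost in \eqref{P} equals
\[
\Big\|\cA^\eps a+\int_0^T\vartheta_TR_\eps^*u\,dt\Big\|^2+\kappa T\int_0^T\|u\|^2dt,
\qquad a:=\mathbf z_0-e^{-iT\cG}\mathbf z_d .
\]
Here $\mathbf z_0$ and $\mathbf z_d$ are formed from $\mathbf y_0$ and $\mathbf y_d$ with $\Omega$. The same holds for \eqref{PM}, with $a_M$ formed with $\Omega_M$. Both functionals are strictly convex and coercive. Their minimizers are
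\begin{equation}\label{hum}
\begin{aligned}
u_\eps^*&=-T^{-1}\vartheta_TR_\eps w_\eps,&\qquad(\kappa+\Gamma_\eps)w_\eps&=\cA^\eps a,\\
(u_i^*)_i&=-T^{-1}\vartheta_TR_Mw_M,&(\kappa+\Gamma_M)w_M&=a_M .
\end{aligned}
\end{equation}
We compare both with the solution $w\in\cX_\eps\times\cX_\eps$ of
\[
(\kappa+\Gamma)w=a,\qquad\Gamma:=(\cA^\eps)^*\Gamma_\eps\cA^\eps .
\]

\begin{lemma}\label{lem:gram}
For $T\ge C/\eps$ one has $\Gamma\ge c$, $\Gamma_M\ge c$ and $\|w\|_{H^r}\le C\mathcal N_r$.
\end{lemma}

\begin{proof}
Let $\omega:=\{|\chi|>\frac12\max|\chi|\}$. By Proposition \ref{prop:type}(iii), the estimate \eqref{W} holds with $s=2$ below $\Lambda_0$. Lemma \ref{lem:window} with $B=\chi\cA^\eps$ gives $\Gamma\ge c$. For $\Gamma_M$ we apply Remark \ref{rem:symbol} to each $b_i(\eps D)v$, use $\sum_i|b_i|^2\ge\frac14$, and apply Lemma \ref{lem:window} again.

The regularity comes from the time cut-off, as in \cite{DL,EZ}. For $K(t)=e^{-it\cG}K(0)e^{it\cG}$ one has $[\cG,K]=iK'$. Integration by parts in $t$ therefore bounds the iterated commutators, $\|\mathrm{ad}_\cG^j\Gamma\|\le C_j$. Now
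\[
(\kappa+\Gamma)\cG^mw=\cG^ma-\sum_{j=1}^m\binom mj(\mathrm{ad}_\cG^j\Gamma)\,\cG^{m-j}w .
\]
Induction on $m$ gives $\|w\|_{H^r}\le C\|a\|_{H^r}\le C\mathcal N_r$.
\end{proof}

\subsection{Error estimates}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
\emph{Step 1: the higher Bloch modes.} We have
\[
(\kappa+\Gamma_\eps)(\cA^\eps w-w_\eps)=g,\qquad g:=\big(1-\cA^\eps(\cA^\eps)^*\big)\Gamma_\eps\cA^\eps w .
\]
The projection $1-\cA^\eps(\cA^\eps)^*$ commutes with $\Omega_\eps$, and $\Omega_\eps\ge c/\eps$ on its range. Moreover, $\|\partial_t^r(\vartheta_T^2R_\eps\cA^\eps w)\|\le C\|w\|_{H^r}$. We integrate by parts $r$ times against the factor $e^{-it\cG_\eps}$ in $R_\eps^*$, and obtain $\|g\|\le C\eps^r\mathcal N_r$. Since $x/(\kappa+x)^2\le1/(4\kappa)$ for $x\ge0$, the control $u:=-T^{-1}\vartheta_TR_\eps\cA^\eps w$ satisfies
\begin{equation}\label{step1}
T\int_0^T\|u-u_\eps^*\|^2dt=\big\|\Gamma_\eps^{1/2}(\kappa+\Gamma_\eps)^{-1}g\big\|^2\le C\kappa^{-1}\eps^{2r}\mathcal N_r^2 .
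\end{equation}

\emph{Step 2: separation of the scales.}
Let $F(x,z)=\sum_kF_k(x)e_k(z)$ belong to $L^2(\R^n\times Y)$, with $F_k\in\cX_\eps$. Set $F^\eps(x):=F(x,x/\eps)$. The terms of $F^\eps$ have disjoint Fourier supports, so $\|F^\eps\|=\|F\|$.

Let $F'$ be another function of this form. Since $\eta_*<\frac14$, the same argument gives $\langle e_lF^\eps,F'^\eps\rangle=\langle e_lF,F'\rangle$ for $|l|\le1/(2\eps)$, where $e_l=e_l(x)$. The Fourier coefficients of $\chi^2$ decay rapidly. Therefore
\begin{equation}\label{twoscale}
|\langle\chi F^\eps,\chi F'^\eps\rangle-\langle\chi F,\chi F'\rangle|\le C\eps^{2M}\|F\|\,\|F'\| .
\end{equation}

Identify $(u_i)_i$ with $\sum_iu_i(x)\phi_i(z)$. Then $R_M(t)=\chi S_M(t)$ and $R_\eps(t)\cA^\eps a=\chi\,(S(t)a)^\eps$, with the bounded Fourier multipliers
\begin{align*}
S(t)a&:=\Phi_0(z;\eps D)(e^{it\Omega}a_++e^{-it\Omega}a_-),\\
S_M(t)a&:=\sum_i\phi_i(z)\,b_i(\eps D)(e^{it\Omega_M}a_++e^{-it\Omega_M}a_-).
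\end{align*}
By \eqref{twoscale}, $\Gamma$ differs from $T^{-1}\int_0^T\vartheta_T^2S^*\chi^2S\,dt$ by $O(\eps^{2M})$.

\emph{Step 3: comparison.}
By \eqref{disp} and Taylor's formula for $\Phi_0$, the symbol of $S(t)-S_M(t)$ is bounded by $C\eps^{2M}T(1+|\xi|)^r$ for $0\le t\le T$. Write
\[
S^*\chi^2S-S_M^*\chi^2S_M=(S-S_M)^*\chi^2S+S_M^*\chi^2(S-S_M).
\]
Multiplication by $\chi^2$ is bounded on $H^r$. Hence Lemma \ref{lem:gram} gives $\|(\Gamma-\Gamma_M)w\|\le C\eps^{2M}T\mathcal N_r$. By \eqref{disp}, also $\|a-a_M\|\le C\eps^{2M}T\mathcal N_r$. Since
\[
(\kappa+\Gamma_M)(w_M-w)=a_M-a+(\Gamma-\Gamma_M)w
\]
and $\Gamma_M\ge c$, the same bound holds for $\|w-w_M\|$. It then holds for the norm of $F(t):=S(t)w-S_M(t)w_M$ as well, uniformly in $t\in[0,T]$. Finally, by \eqref{hum},
\[
u-\sum_i\phi_i(\cdot/\eps)u_i^*=-T^{-1}\vartheta_T\,\chi\,F(t)^\eps .
\]
The norm of this function in $L^2((0,T)\times\R^n)$ is at most $CT^{-1/2}\eps^{2M}T\mathcal N_r$. Together with \eqref{step1}, this proves \eqref{opt}.
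\end{proof}

\section{Outlook}

Several questions are not settled here. Our controls act in the interior, and we do not treat boundary controls at the band edges. In Theorem \ref{thm:per}, the periodicity of $\omega$ restricts the interacting frequencies to a lattice. We do not know whether it suffices that $\omega$ contains a ball of fixed radius in every unit cube. For $n\ge2$, our proof also gives no bound on the growth of the type $s$ with $\Lambda$.

Theorem \ref{thm:opt} concerns data prepared in the lowest band. Theorem \ref{thm:per} provides the corresponding bound on the Gramian in the higher bands as well. It is therefore natural to look for effective optimal control problems that describe the short waves generated by unprepared data.

\end{document}
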